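\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}

\title{Measures and the isomorphism problem for tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Babai and Luks showed in 1983 that isomorphism of tournaments on $n$ vertices can be decided in time $n^{O(\log n)}$. We show that the exponent can be made $o(\log n)$: there is a deterministic algorithm running in time $n^{O(\log n/\log\log n)}$. The proof treats the extension numbers of the Weisfeiler--Leman coloring as a measure, in the manner of Harman and Snowden. We use the relations among one-point extensions, which resemble Snowden's for the colored circle, to show that no tournament carries the kind of measure that would slow the algorithm down.
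\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A \emph{tournament} is an orientation of a complete graph. Its automorphism group has odd order, and so is solvable \cite{FT}. This makes tournaments well suited to the group-theoretic method of Luks \cite{Luks}, and Babai and Luks \cite{BL} used that method to test isomorphism in time $n^{O(\log n)}$. The logarithm has a simple source. In a regular tournament one guesses the image of a vertex, at a cost of a factor $n$, and this only cuts the tournament in half.

Faster algorithms are known for restricted classes, such as $k$-spanning tournaments \cite{APR} and tournaments of small twin width \cite{GN}. Babai's quasipolynomial algorithm for graphs \cite{Babai} does not improve the bound for tournaments. To our knowledge, it has remained open whether general tournaments can be handled in time $n^{o(\log n)}$. We answer this question.

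Our language of measures comes from a different subject. Harman and Snowden \cite{HS} defined a \emph{measure} on a class of finite structures. It assigns a number to each extension, and these numbers obey the identities that counts of extensions would obey. Snowden \cite{Snowden} classified the measures for the colored circle by reducing to one-point extensions. Their values satisfy two relations: two points can be added in either order, and a new point splits an extension into finer ones. These relations turn out to have very few solutions.

The Weisfeiler--Leman algorithm attaches numbers satisfying the same two relations to any tournament. We identify the solutions that would obstruct a faster isomorphism test, and prove that they do not exist.

\subsection{Statement of results}

\begin{theorem} \label{thm:main}
There is a deterministic algorithm that decides whether two tournaments on $n$ vertices are isomorphic in time $n^{O(\log n/\log\log n)}$. If they are, it outputs an isomorphism and generators for the automorphism group.
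\end{theorem}

The algorithm rests on a structural result. Logarithms are to base~2. Throughout, $n$ exceeds a sufficiently large absolute constant $n_0$, and we put
\[
m=\lfloor (\log n)^{1/4} \rfloor, \qquad K=m^m.
\]
The parameter $K$ is very small compared with $n$; we will freely use
\begin{equation} \label{eq:large}
K^{10m^2+3}<n.
\end{equation}
The Weisfeiler--Leman algorithm sorts the tuples of at most $2m$ vertices into \emph{types} (\S\ref{ss:types}). For a tuple $A$ and a vertex $x$, let $\mu(x/A)$ be the number of vertices $x'$ such that $(A,x')$ has the type of $(A,x)$. We call a tournament \emph{primitive} if all vertices have the same type and the only equivalence relations that are unions of types are the two trivial ones.

\begin{theorem} \label{thm:small}
A primitive tournament on $n>n_0$ vertices has at least one of the following properties.
\begin{enumerate}[(a)]
\item There are distinct vertices $x,y$ with $\mu(y/x)<n/m$.
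\item There is a tuple $A$, of some length $1 \le k \le m$, such that more than $m^{2k}$ vertices $x$ satisfy $\mu(x/A)<n/m^k$.
\end{enumerate}
\end{theorem}

In either case, each guessed vertex will shrink the problem by a factor of about $m$, rather than~2.

\begin{remark}
Theorem~\ref{thm:small} is false for graphs. Take a non-degenerate quadratic form $Q$ on $\mathbf{F}_2^{2d}$, and join $x$ to $y$ when $Q(x-y)=1$. By Witt's theorem, if $A$ has length $k$ then $\mu(x/A)$ is about $n/2^k$ for every $x$ outside the affine span of $A$. The main task is to rule out a tournament that imitates this example.
\end{remark}

\subsection{Summary of proof}

To prove Theorem~\ref{thm:small}, we suppose that (a) and (b) both fail, and argue in four steps.
\begin{enumerate}[(1)]
\item Each one-point extension has either very small or very large measure. Since points can be added in any order, this yields a dimension theory for tuples.
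\item After a canonical refinement, the partitions of the vertex set defined by independent tuples are almost statistically independent.
\item The dimension theory is non-trivial: some short tuple of distinct vertices is dependent. Otherwise the number of types would grow doubly exponentially.
\item After fixing a few vertices, the relevant types are determined by pairs. A minimal dependency then assigns a sign to the ``arc from $x$ to itself.'' Two independent dependencies through $x$ must assign opposite signs, and we can find three.
\end{enumerate}

\subsection{Related work}

With \cite{Snowden} we share the language of measures and one-point extensions, but no theorems. Our systems of types are essentially the antisymmetric $m$-schemes of \cite{IKS}. Steps (1) and (2) are finite versions of algebraic closure, strong types and the independence theorem from model theory; see \cite{CH}. The spectral argument in (2) is modeled on Tao's \cite{Tao}. The cubic tensors in (3) are those underlying the Krein condition \cite{CGS}, and (4) resembles self-correction \cite{BLR}. The group-theoretic tools are due to Luks \cite{Luks}, Babai--Luks \cite{BL} and Miller \cite{Miller}, and our treatment of case (a) follows \cite{APR}.

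We do not obtain a polynomial-time algorithm, and $n_0$ is far too large for practical use.

\subsection{Outline}

Types and their measure are introduced in \S\ref{s:types}. Steps (1) and (2) occupy \S\ref{s:gap}, and steps (3) and (4) occupy \S\ref{s:circuit}. The algorithm is given in \S\ref{s:alg}.

\subsection{Notation}

\begin{description}[align=right,labelwidth=2.25cm,leftmargin=!]
\item[$T$] a tournament with vertex set $V$ of size $n$
\item[$F$] the matrix with $F(x,y)=1,-1,0$ when $x \to y$, $y \to x$, $x=y$
\item[$AB$] the concatenation of the tuples $A$ and $B$
\item[$|A|$] the length of the tuple $A$
\item[$A \subset B$] every entry of $A$ occurs in $B$
\item[{$[x]_A$}] the cell of $x$ over $A$ (\S\ref{ss:cells})
\end{description}

\section{Types and their measure} \label{s:types}

\subsection{Types} \label{ss:types}

We use the following form of the Weisfeiler--Leman algorithm; see \cite{CFI} for background. Color each tuple $A=(a_1,\ldots,a_k)$, with $k \le 2m$, by the matrix $(F(a_i,a_j))$. In each round, append two pieces of data to the color of $A$:
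\begin{itemize}
\item the colors of all tuples $(a_{i_1},\ldots,a_{i_l})$ with $l \le 2m$, listed by index sequence;
\item if $k<2m$, the multiset of colors of the tuples $Ax$ with $x \in V$.
\end{itemize}
Renumber the colors after each round, and stop when the partition no longer changes. This takes time $n^{O(m)}$. The final color of a tuple is its \emph{type}. If we process two tournaments together, with common names for the colors, then isomorphisms preserve types.

Write $A \equiv A'$ if the tuples have the same type, and $B \equiv_A B'$ if $AB \equiv AB'$. The equivalence classes of $\equiv_A$ on $V$ are the \emph{classes over $A$}. If $A \subset A'$ then each class over $A$ is a disjoint union of classes over $A'$. All tuples below have length at most $2m$.

\subsection{The measure}

Let $\mu(B/A)$ be the number of tuples $B'$ with $B' \equiv_A B$. Since the coloring is stable, this number depends only on the type of $AB$, and
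\begin{equation} \label{eq:mult}
\mu(BC/A)=\mu(B/A)\,\mu(C/AB)=\mu(C/A)\,\mu(B/AC).
\end{equation}
This identity and the splitting of classes are the counterparts of the two relations in \cite{Snowden}.

Stability also gives the \emph{extension property}: if $A \equiv A'$ and $B$ is any tuple, then $AB \equiv A'B'$ for some $B'$. In particular, if $\mu(x/A)=1$ then $B \equiv_A B'$ implies $B \equiv_{Ax} B'$.

\subsection{Definability}

A function or relation on tuples is \emph{invariant} if it depends only on the type. Invariant functions are closed under pointwise operations, re-indexing of variables, and summation over a variable. A function or relation on $V^l$ is \emph{$A$-definable} if it is constant on the classes of $\equiv_A$.

The $A$-definable $V \times V$ matrices thus form an algebra, which contains $F$ and the identity. It contains the spectral projections of each of its Hermitian members, since these are polynomials in the matrix.

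\subsection{Primitive tournaments}

We need the following standard bound; see \cite{DGS}.

\begin{lemma} \label{lem:few}
Let $v_1,\ldots,v_N \in \bR^f$ be distinct vectors of equal length. If the inner products $\langle v_i,v_j \rangle$ with $i \ne j$ take $s$ values, then $N \le (f+1)^s$.
\end{lemma}

\begin{proof}
Let $p_i(v)=\prod_\alpha(\langle v_i,v \rangle-\alpha)$, where $\alpha$ runs over the $s$ values. Then $p_i(v_j)$ is non-zero exactly when $i=j$. So the $p_i$ are linearly independent polynomials of degree at most $s$ in $f$ variables.
\end{proof}

A tournament with a single type of vertex is regular, and so has odd order. The next result explains why Theorem~\ref{thm:small}(b) is useful.

\begin{proposition} \label{prop:profile}
Suppose $T$ is primitive and $\mu(y/x) \ge n/m$ for all $x \ne y$. Let $W \subset V$ be non-empty, and let $C \subset V \setminus W$ be a set of vertices that all have the same out-neighbors in $W$. Then $|C| \le n/|W|+n/K^2$.
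\end{proposition}

\begin{proof}
The matrix $G=FF^t$ is invariant and positive semi-definite. It kills the constant vector and has trace $n(n-1)$. Let $\lambda$ be its largest eigenvalue, $P$ the projection onto the eigenspace, and $f$ the rank of $P$.

Equality of rows of $P$ is an invariant equivalence relation. The rows are not all equal, since $P$ is non-zero and kills the constant vector. By primitivity they are distinct. There are at most $m$ types of pairs of distinct vertices, so Lemma~\ref{lem:few} gives $(f+1)^m \ge n$. Thus $f \ge K^5$ and $\lambda \le n^2/K^5$.

It follows that $\sum_{x,y} G(x,y)^2 \le \lambda n^2 \le n^4/K^5$. Each type of pairs of distinct vertices contains at least $n^2/m$ pairs, so $|G(x,y)| \le n/K^2$ for $x \ne y$. For $w \in W$, let $\sigma_w$ be the common value of $F(w,\cdot)$ on $C$. Then
\[
|C|\,|W|^2 \le \sum_{x \in V}\Big(\sum_{w \in W}\sigma_w F(w,x)\Big)^2 \le |W|\,n+|W|^2\,n/K^2. \qedhere
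\]
\end{proof}

\section{Measures with a gap} \label{s:gap}

In \S\ref{s:gap} and \S\ref{s:circuit}, we assume that $T$ is primitive and that both alternatives in Theorem~\ref{thm:small} fail.

\subsection{Dimension}

Let $|A| \le m$. A vertex $x$, or its class, is \emph{generic} over $A$ if $\mu(x/A) \ge n/K$, and \emph{algebraic} otherwise. Since (b) fails, at most $m^{2|A|} \le K^2$ vertices are algebraic over $A$. So any set of more than $K^2$ vertices contains one that is generic over $A$.

For $|A|+|B| \le m$, let $\dim(B/A)$ be the number of $i$ such that $b_i$ is generic over $Ab_1 \cdots b_{i-1}$. If this number is $d$ then \eqref{eq:mult} gives
\[
n^dK^{-m} \le \mu(B/A) \le n^dK^{2m}.
\]
As $K^{3m}<n$, the measure determines $d$. Hence the dimension does not depend on the order of $B$, and we have
\[
\dim(BC/A)=\dim(B/A)+\dim(C/AB), \qquad \dim(B/AC) \le \dim(B/A).
\]

We say that $B$ is \emph{independent} from $C$ over $A$ if the last inequality is an equality. This condition is symmetric in $B$ and $C$, and passes to subtuples of each. We say that $B$ is \emph{free} over $A$ if $\dim(B/A)=|B|$. When $A$ is empty we omit it. Since (a) fails, every pair of distinct vertices is free.

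Given $A,B,C$ of total length at most $m$, there is $B' \equiv_A B$ that is independent from $C$ over $A$. Indeed, choose the entries of $B'$ in turn by the extension property. Whenever the next entry ranges over a generic class, choose it generic over $A$, $C$ and the earlier entries.

\subsection{Cells} \label{ss:cells}

Let $|A|<m$ and let $X$ be a generic class over $A$. Consider an $A$-definable equivalence relation on $X$ with at most $K^2$ parts. Its parts have equal size, which is at least $n/K^3>K^2$. The part containing $x$ is $Ax$-definable, so it contains a generic class over $Ax$. Thus the parts have size at least $n/K$, and there are at most $K$ of them.

It follows that such relations are closed under intersection, and so there is a finest one. We call its parts \emph{cells over $A$}. For $x$ generic over $A$ we write $[x]_A$ for its cell, and we write $x \approx_A x'$ if $x$ and $x'$ lie in a common cell. We record three properties.
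\begin{itemize}
\item Each cell has size at least $n/K$, so there are at most $K$ cells over $A$ in all.
\item If $A \subset A'$ then each cell over $A'$ lies in a cell over $A$. This is because $\approx_A$ is $A'$-definable.
\item The relation $x \approx_A x'$ is invariant in $(A,x,x')$. Indeed, whether a given set of types defines an equivalence relation with at most $K^2$ parts depends only on the type of $A$.
\end{itemize}

\subsection{Independence of cells}

The main result of this section is the following.

\begin{proposition} \label{prop:mix}
Let $A \subset A'$, with $|A| \le m/2$ and $|A'|<m$, and let $y$ be generic over $A'$. Let $X$ be a cell over $A$. Let $X' \subset X$ be a cell over $A'$ and let $Y \subset X$ be a cell over $Ay$. Then
\[
|X' \cap Y|=(1+\theta)\,\frac{|X'|\,|Y|}{|X|}, \qquad |\theta| \le 1/K.
\]
In particular, $X' \cap Y$ has more than $K^2$ elements.
\end{proposition}

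We first show that matrices of low rank cannot see inside a cell.

\begin{lemma} \label{lem:lowrank}
Let $|A| \le m/2$, and let $P$ be an $A$-definable real orthogonal projection of rank at most $K^9$, with rows $v_x$. Then $x \approx_A x'$ implies $v_x=v_{x'}$.
\end{lemma}

\begin{proof}
Fix a generic class $X$ over $A$. Suppose $v_x=v_{x'}$ for some $x,x' \in X$ with $x'$ generic over $Ax$. The fibers of $v$ on $X$ have equal size, which is then at least $n/K$. So there are at most $K$ fibers, and they are unions of cells, as required.

Suppose there is no such pair. Let $A \subset A'$ with $|A'|<m$, and let $X' \subset X$ be a generic class over $A'$. Greedily choose $x_1,\ldots,x_N \in X'$, with $N \ge n/K^3$, so that $x_j$ is generic over $A'x_i$ whenever $i<j$. The vectors $v_{x_i}$ are distinct and have equal length. If $s$ is the number of values $P(x_i,x_j)$ with $i<j$, then Lemma~\ref{lem:few} gives $K^{10s+3} \ge n$. Thus $s>m^2$ by \eqref{eq:large}.

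Fix $x \in X'$. By the extension property, each of these values is $P(x,x')$ for some $x' \in X'$ generic over $A'x$. Hence $X'$ contains more than $m^2$ generic classes over $A'x$, and one of them has size less than $|X'|/m^2$. Starting from $(A,X)$, we can repeat this step $m-|A| \ge m/2$ times. The result is a generic class of size less than $n/m^m$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
For $z \in V$, let $\pi_z$ be the orthogonal projection of $\bR^V$ onto the span of the indicator functions of the cells over $Az$. The matrix $M=\frac1n\sum_z \pi_z$ is $A$-definable and positive semi-definite, with trace at most $K$. Let $P$ be its spectral projection for the eigenvalues that are at least $K^{-8}$. Then $P$ has rank at most $K^9$.

For a cell $C$ over $A'$, contained in the cell $D$ over $A$, put $g_C=1_C-\frac{|C|}{|D|}1_D$. Lemma~\ref{lem:lowrank} gives $Pg_C=0$, and so
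\[
\frac1n\sum_z \|\pi_z g_C\|^2=\langle Mg_C,g_C \rangle \le K^{-8}n.
\]
Thus $\Delta(z)=\sum_C \|\pi_z g_C\|^2$ has mean at most $K^{-7}n$. The function $\Delta$ is $A'$-definable, since a sum over cells is a sum over generic vertices $x$ with weights $|[x]_{A'}|^{-1}$. As $y$ is generic over $A'$, we find $\Delta(y) \le K^{-6}n$. Therefore
\[
\Big|\,|X' \cap Y|-\frac{|X'|\,|Y|}{|X|}\Big|=|\langle 1_Y,\pi_y g_{X'} \rangle| \le \frac{n}{K^3}.
\]
Since $|X'|\,|Y|/|X| \ge n/K^2$, the estimate follows.
\end{proof}

By primitivity, $V$ is the only cell over the empty tuple. The proposition therefore gives:
\begin{equation} \label{eq:meet}
\parbox{0.8\textwidth}{If $|A|<m$ and $y$ is generic over $A$, then every generic class over $A$ meets every generic class over $y$ in more than $K^2$ vertices.}
\end{equation}

\subsection{Density of a pair}

For a pair $(x,y)$ that is free over $A$, put
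\[
\rho_A(x,y)=\frac{|[x]_{Ay}|}{|[x]_A|} \le 1.
\]
This depends only on the type of $Axy$.

\begin{lemma} \label{lem:rho}
Let $|A| \le m/2$, and let $(x,y)$ be free over $A$.
\begin{enumerate}[(a)]
\item If $A \subset A'$, with $|A'| \le m-2$, and $(x,y)$ is free over $A'$, then
\[
\rho_{A'}(x,y) \le (1+1/K)\,\rho_A(x,y).
\]
\item We have $\rho_A(x,y) \ge 1/(2m^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Proposition~\ref{prop:mix} to $[x]_{A'} \cap [x]_{Ay}$, which contains $[x]_{A'y}$.

(b) Let $j=\lceil m/3 \rceil$. Choose $(y_1,\ldots,y_j)$ free over $Ax$, with $y_i \equiv_{Ax} y$ for all $i$. Then $(x,y_i)$ is free over $Ay_1 \cdots y_{i-1}$, and (a) gives
\[
n/K \le |[x]_{Ay_1 \cdots y_j}| \le (2\rho_A(x,y))^j\,n.
\]
Now use $K^{1/j} \le m^3$.
\end{proof}

\section{Circuits} \label{s:circuit}

\subsection{Existence}

A \emph{circuit over $A$} is a tuple of distinct vertices that is not free over $A$, but whose proper subtuples are all free over $A$.

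\begin{proposition} \label{prop:circuit}
There are a tuple $S_0$ of length $O(\log^2 m)$ and a circuit $(x,u_1,\ldots,u_r)$ over $S_0$ such that $2 \le r \le 5\log m$ and $\mu(x/S_0u_1 \cdots u_r)=1$.
\end{proposition}

The main point is to find any short dependency.

\begin{lemma} \label{lem:depend}
Some tuple of at most $5\log m$ distinct vertices is not free.
\end{lemma}

\begin{proof}
Suppose that all such tuples are free. For a tuple $A$ of $k \le 5\log m-1$ distinct vertices, all classes over $A$ in $V \setminus A$ are then generic. Let $d(A)$ be their number, and let $d_k \le K$ be the maximum of $d(A)$. By \eqref{eq:meet}, a new vertex has both in-neighbors and out-neighbors in each of these classes. Thus $d_{k+1} \ge 2d_k$, and $d_k \ge 2^k$. We will show that $d_k$ grows much faster.

Modulo~2, the matrix $F$ is the all-ones matrix plus the identity, so its rank is at least $n-1$. The spectrum of the Hermitian matrix $\sqrt{-1}\,F$ is symmetric about~0. Hence the projection $E$ onto its positive part has rank $(n-1)/2$. Since $E$ is invariant, its diagonal entries all equal $e=(n-1)/(2n)$, and
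\[
\sum_{x \ne y}|E(x,y)|^2=e-e^2 \ge 1/5
\]
for each $y$. So there is a generic class over $y$ on which $|E(\cdot,y)|^2 \ge 1/(5n)$.

Let $1 \le k \le 5\log m-3$, and choose $A$ with $d(A)=d_k$. For a generic class $X$ over $A$, let $E_y^X$ be the restriction of $E(\cdot,y)$ to $X$. The Gram matrix $Q_X$ of these vectors is $A$-definable and has operator norm at most~1. For distinct $y,y' \in V \setminus A$ we have
\[
Q_X(y,y) \ge \frac1{5K}, \qquad |Q_X(y,y')|^2 \le \frac Kn.
\]
For the first bound, \eqref{eq:meet} shows that $X$ contains a generic class over $Ay$ on which $|E(\cdot,y)|^2 \ge 1/(5n)$. For the second, the row $Q_X(y,\cdot)$ has norm at most~1, and is constant on the class of $y'$ over $Ay$, which is generic.

Now let $X_1,X_2,X_3$ be generic classes over $A$. Consider the functions
\[
E_y^{X_1} \otimes E_y^{X_2} \otimes E_y^{X_3} \qquad (y \in V \setminus A)
\]
on $X_1 \times X_2 \times X_3$. Their Gram matrix has diagonal entries at least $(5K)^{-3}$. In each row, the absolute values of the other entries sum to at most $K^{3/2}n^{-1/2}$, which is smaller. So these functions are linearly independent. Summing over $y$ in each generic class over $A$ gives $d_k$ linearly independent $A$-definable functions. Therefore $X_1 \times X_2 \times X_3$ contains at least $d_k$ classes of $\equiv_A$.

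Thus $(V \setminus A)^3$ has at least $d_k^4$ such classes. Choosing one coordinate at a time, we see that it has at most $d_k(d_{k+1}+1)(d_{k+2}+2)$. Since $d_{k+1} \le d_{k+2}/2$ and $d_{k+2} \ge 8$, this is at most $d_kd_{k+2}^2$. We conclude that $d_{k+2} \ge d_k^{3/2}$. With $i=\lceil 2\log m \rceil$, we get
\[
\log d_{2i+1} \ge (3/2)^i>m\log m=\log K,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:circuit}]
A shortest tuple as in Lemma~\ref{lem:depend} is a circuit $(x,u)$ over the empty tuple. Here $r=|u|$ is at least~2, since pairs of distinct vertices are free, and $\mu(x/u) \le m^{2r}$.

Start with $S_0$ empty. Suppose the class of $x$ over $S_0u$ contains distinct vertices $x_1,x_2$. By \eqref{eq:meet}, there is a vertex $c$, generic over $S_0u$, with $x_1 \to c \to x_2$. The class therefore splits over $S_0uc$. Replace $x$ by a member of a smallest part; then $(x,u)$ is still a circuit over $S_0$. Since $u$ is free over $S_0c$, the tuple $(x,u)$ is independent from $c$ over $S_0$, and so is a circuit over $S_0c$. Append $c$ to $S_0$. Each such step at least halves $\mu(x/S_0u)$, so the process ends within $2r\log m$ steps.
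\end{proof}

\subsection{Reduction to pairs}

Fix $S_0$ and $(x,u)$ as in Proposition~\ref{prop:circuit}. Choose $v \equiv_{S_0x} u$ independent from $u$ over $S_0x$, and $w \equiv_{S_0x} u$ independent from $uv$ over $S_0x$. Put $Z=(x,u,v,w)$. The following statements hold for $S=S_0$.
\begin{enumerate}[(Z1)]
\item The tuples $(x,u)$, $(x,v)$, $(x,w)$ are circuits over $S$, and
\[
\mu(x/Su)=\mu(x/Sv)=\mu(x/Sw)=1.
\]
\item Any one of $u,v,w$, followed by a proper subtuple of another, is free over $S$.
\end{enumerate}
For (Z2), note that a proper subtuple of $v$ is free over $Sx$, and hence over $Sxu$. Since $r \ge 2$, it follows that any two entries of $Z$ in different positions form a free pair over $S$.

Call $S \supset S_0$ \emph{admissible} if it is independent from $Z$ over $S_0$. Subtuples of $Z$ then have the same dimension over $S$ as over $S_0$, so (Z1) and (Z2) persist. For admissible $S$, put
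\[
\Phi(S)=\prod \rho_S(z,z'),
\]
where the product is over ordered pairs of distinct entries of $Z$.

Start with $S=S_0$. As long as there is a tuple $A$ of length at most $2r$ such that $SA$ is admissible and $\Phi(SA) \le \frac23\Phi(S)$, replace $S$ by $SA$. While $|S| \le m/2$, Lemma~\ref{lem:rho}(b) gives
\[
(2m^3)^{-(3r+1)^2} \le \Phi(S) \le 1.
\]
So the process stops after $O(r^2\log m)$ steps, with $|S|=O(\log^4 m)$. In particular $|S| \le m/4$. We fix this $S$, and call a pair \emph{saturated} if it is $\equiv_S$ to a pair of distinct entries of $Z$.

\begin{proposition} \label{prop:join}
Let $b=(b_1,\ldots,b_s)$ be free over $S$, with $1 \le s \le 2r$. Let $z$ be a vertex such that each pair $(z,b_i)$ is saturated. Then the vertices of $\bigcap_i [z]_{Sb_i}$ that are generic over $Sb$ form exactly one cell over $Sb$.
\end{proposition}

We denote this cell by $\beta(z;b)$. If $z$ is generic over $Sb$, it is just $[z]_{Sb}$. However, the proposition also applies when $z$ is algebraic over $Sb$.

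\begin{lemma} \label{lem:join}
Let $|A| \le 2r$, and let $(z,z')$ be saturated and free over $SA$. Then the set $I=[z]_{SA} \cap [z]_{Sz'}$ contains only one cell over $SAz'$.
\end{lemma}

\begin{proof}
If not, $I$ contains a cell $[t]_{SAz'}$ of size at most $|I|/2$. The pair $(t,z')$ is free over $SA$, and Proposition~\ref{prop:mix} gives
\[
\rho_{SA}(t,z') \le \tfrac12(1+1/K)\,\rho_S(z,z').
\]
Since $t \approx_{Sz'} z$, we have $(t,z') \equiv_S (z,z') \equiv_S (z_1,z_2)$ for some entries $z_1,z_2$ of $Z$.

Choose $A^*$ with $(z_1,z_2,A^*) \equiv_S (t,z',A)$, and independent from $Z$ over $Sz_1z_2$. As $(z_1,z_2)$ is free over $SA^*$, we have
\[
\dim(A^*/SZ)=\dim(A^*/Sz_1z_2)=\dim(A^*/S).
\]
So $SA^*$ is admissible. Use the bound above for the pair $(z_1,z_2)$, and Lemma~\ref{lem:rho}(a) for the other pairs. We find
\[
\Phi(SA^*) \le \tfrac12(1+1/K)^{(3r+1)^2}\,\Phi(S) \le \tfrac23\Phi(S),
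\]
contrary to the choice of $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:join}]
We use induction on $s$, the case $s=1$ being clear. Put $A=(b_1,\ldots,b_{s-1})$. The cells $\beta(z;A)$ and $[z]_{Sb_s}$ both lie in $[z]_S$. By Proposition~\ref{prop:mix}, their intersection contains a vertex $t$ that is generic over $Sb$. The set in question consists of all such $t$, and is a union of cells over $Sb$. The pair $(t,b_s)$ is saturated and free over $SA$, so Lemma~\ref{lem:join} shows that there is only one cell.
\end{proof}

\subsection{The sign of a circuit}

Since $\mu(x/Su)=1$, the function $F(x,\cdot)$ is $Su$-definable. It is therefore constant on the cell $\beta(x;u)$, which does not contain $x$. Let $\tau(u) \in \{\pm1\}$ be its value there, and define $\tau(v)$ and $\tau(w)$ in the same way.

\begin{proposition} \label{prop:sign}
Any two of $\tau(u)$, $\tau(v)$, $\tau(w)$ are opposite.
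\end{proposition}

\begin{proof}
We treat $u$ and $v$; the other cases are identical. The plan is to move the last entry of $v$, which moves $x$ to a new vertex $y$, and then to read off $F(x,y)$ from each of the two circuits.

Put $v^-=(v_1,\ldots,v_{r-1})$, and choose $c \in [x]_{Sv_r}$ generic over $Suv$. By (Z2), the tuple $b=(u,v^-,c)$ is free over $S$. Each pair $(v_r,b_i)$ is saturated; for the last entry, this is because $(v_r,c) \equiv_S (v_r,x)$. Choose $e \in \beta(v_r;b)$.

If $b'$ is a non-empty subtuple of $b$ and $v_r$ is generic over $Sb'$, then $e$ and $v_r$ both lie in $\beta(v_r;b')$. By (Z1), (Z2) and the choice of $c$, this gives
\begin{equation} \label{eq:move}
e \approx_{Sb'} v_r \qquad \text{for } b'=v^-,\quad (v^-,u_i),\quad (v^-,c),\quad (u,c).
\end{equation}
For $t \equiv_{Sv^-} v_r$, there is a unique vertex $f(t)$ with $(t,f(t)) \equiv_{Sv^-} (v_r,x)$, by (Z1). Put $y=f(e)$ and $v'=(v^-,e)$, so that $(y,v') \equiv_S (x,v)$. We establish three facts.

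\emph{(i) If $a$ is an entry of $u$ or of $v^-$, then $y \approx_{Sa} x$.} Let $X$ be the class of $v_r$ over $Sv^-a$. For $t \in X$, the extension property and the uniqueness of $f(t)$ give $(t,f(t)) \equiv_{Sv^-a} (v_r,x)$. In particular, $f(t)$ is generic over $Sa$. Thus $f(t) \approx_{Sa} f(t')$ is an $Sv^-a$-definable equivalence relation on $X$ with at most $K$ parts. Its parts are unions of cells, so it relates $e$ to $v_r$ by \eqref{eq:move}.

\emph{(ii) We have $y \approx_{Se} x$.} Recall that $x \approx_{Sv_r} c$. Taking $b'=(v^-,c)$ in \eqref{eq:move} gives $(e,y,c) \equiv_S (v_r,x,c)$, and so $y \approx_{Se} c$. Taking $b'=(u,c)$, and using $\mu(x/Su)=1$, gives $(e,x,c) \equiv_S (v_r,x,c)$, and so $x \approx_{Se} c$.

\emph{(iii) The vertex $y$ is generic over $Su$, and $x$ is generic over $Sv'$.} The tuple $(u,v')$ is free over $S$. Since $x$ is algebraic over $Su$ and $y$ is algebraic over $Sv'$, the tuples $(x,u)$ and $(y,v')$ are independent over $S$. Both $x$ and $y$ are generic over $S$, so the claim follows.

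By (i) and (iii), we have $y \in \beta(x;u)$, and so $F(x,y)=\tau(u)$. By (i), (ii) and (iii), we have $x \in \beta(y;v')$. Choose $p$ with $(x,v,p) \equiv_S (y,v',x)$. Then $p \in \beta(x;v)$, and so $F(y,x)=F(x,p)=\tau(v)$. Since $F$ is skew-symmetric, $\tau(u)=-\tau(v)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}

If both alternatives fail, then Proposition~\ref{prop:sign} produces three elements of $\{\pm1\}$ that are pairwise opposite. This is impossible. \qed

\section{The algorithm} \label{s:alg}

\subsection{Solvable cosets}

A \emph{solvable coset} from a finite set $\Omega$ to a finite set $\Omega'$ is either the empty set or a set $\sigma\Gamma$, where $\sigma \colon \Omega \to \Omega'$ is a bijection and $\Gamma$ is a solvable permutation group on $\Omega$. We store it as $\sigma$ together with generators for $\Gamma$. By \cite{FT}, the set $\Iso(T,T')$ of isomorphisms between two tournaments is a solvable coset.

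If a coset is given as a union of cosets, generators for it are obtained from the generators of the pieces and the quotients of their representatives. We use the standard polynomial-time routines for orbits, blocks and kernels, and the following two results.

\begin{theorem}[\cite{Palfy,Wolf}] \label{thm:PW}
A primitive solvable permutation group of degree $b$ has order at most $b^4$.
\end{theorem}

\begin{theorem}[\cite{Luks,BL}] \label{thm:Luks}
Given a solvable coset from $\Omega$ to $\Omega'$ and colorings of $\Omega^2$ and $(\Omega')^2$, one can compute its subcoset of color-preserving elements in polynomial time.
\end{theorem}

The next lemma is Miller's \cite{Miller}. We include the argument for solvable groups.

\begin{lemma} \label{lem:Miller}
Let $\mathcal C=\sigma\Gamma$ be a solvable coset from $\Omega$ to $\Omega'$, and let $\mathcal H$ and $\mathcal H'$ be sets of subsets of $\Omega$ and $\Omega'$. The elements of $\mathcal C$ that carry $\mathcal H$ onto $\mathcal H'$ can be computed in time polynomial in $|\Omega|+|\mathcal H|+|\mathcal H'|$.
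\end{lemma}

\begin{proof}
For a $\Gamma$-stable set $W \subset \Omega$, put $\mathcal H|_W=\{H \cap W : H \in \mathcal H\}$. We recursively compute the coset $\mathcal C_W$ of elements that carry $\mathcal H|_W$ onto $\mathcal H'|_{\sigma W}$. If $|W|=1$ then $\mathcal C_W$ is $\mathcal C$ or empty.

If $W$ is a disjoint union of non-empty stable sets $W_1$ and $W_2$, first compute $(\mathcal C_{W_1})_{W_2}$. Adjoin $\mathcal H|_{W_1}$ and $\mathcal H|_{W_2}$ to its domain. As $\mathcal H|_W$ is a subset of their product, Theorem~\ref{thm:Luks} yields $\mathcal C_W$.

If $\Gamma$ is transitive on $W$, choose a system of $b \ge 2$ blocks on which it acts primitively. By Theorem~\ref{thm:PW}, $\mathcal C$ is a union of at most $b^4$ cosets of the kernel of this action. Treat each of these one block at a time, as in the previous paragraph. This makes at most $b^5$ calls on sets of size $|W|/b$, so the total number of calls is polynomial.
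\end{proof}

Write $T[B]$ for the tournament induced on $B$. The following wreath product construction assembles the results of recursive calls.

\begin{lemma} \label{lem:cover}
Let $(B_i)_{i \in I}$ and $(B'_i)_{i \in I'}$ be families of $q \le n$ non-empty vertex sets in $T$ and $T'$, with $|B_i| \le t$ for all $i$. Let $\mathcal C$ be a solvable coset from $I$ to $I'$. Consider the isomorphisms
\[
\varphi \colon T[\textstyle\bigcup B_i] \to T'[\bigcup B'_i]
\]
for which some $\gamma \in \mathcal C$ satisfies $\varphi(B_i)=B'_{\gamma(i)}$ for all $i$. They form a solvable coset, which can be computed in polynomial time using at most $4q^2$ calls to $\Iso$ on tournaments of order at most $t$.
\end{lemma}

\begin{proof}
If some $B'_i$ has more than $t$ elements, the answer is empty. Otherwise, compute the isomorphisms between all pairs of the $2q$ induced tournaments. Using Theorem~\ref{thm:Luks}, retain only those $\gamma \in \mathcal C$ that preserve isomorphism classes.

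The systems $(\gamma,(\varphi_i))$ with $\varphi_i \in \Iso(T[B_i],T'[B'_{\gamma(i)}])$ form a coset of bijections $\coprod B_i \to \coprod B'_i$. Its group is an extension of a solvable group by $\prod \Aut(T[B_i])$, and so is solvable. Generators are given by those of the factors and lifts of those of the quotient. Color each pair in the disjoint union by the value of $F$ on the underlying vertices, do the same for $T'$, and apply Theorem~\ref{thm:Luks}. The color~0 records equality of vertices, so the surviving elements descend to exactly the required maps.
\end{proof}

\subsection{The recursion}

We now compute $\Iso(T,T')$ for tournaments of the same order $n$. If $n \le n_0$, we use brute force. Otherwise we compute types for both tournaments, and follow the first case below that applies to $T$.

Each set or relation that we define in $T$ by means of types has a counterpart in $T'$, defined by the same types. If the counterpart has the wrong size, or fails to have a property stated for $T$, then the current branch contains no isomorphism and we discard it.

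\emph{Case 1: there is more than one type of vertex.} Split $V$ into one type and its complement, and call $\Iso$ on the two parts. Apply Theorem~\ref{thm:Luks} to the product of the resulting cosets.

\emph{Case 2: $T$ is not primitive.} The weak components of a type of pairs define an invariant equivalence relation, so we can find a non-trivial one by trying each type. It has $b$ parts of size $n/b$. Since $n$ is odd, both numbers are odd and at least~3. Orient each pair of parts according to the majority of the arcs between them. This gives a tournament of order $b$, on which we call $\Iso$. Then apply Lemma~\ref{lem:cover} to the parts.

\emph{Case 3: Theorem~\ref{thm:small}(a) holds.} Let $R$ be the digraph formed by the pairs having the type of $(x,y)$. It is weakly connected by primitivity. All of its in-degrees and out-degrees are equal, so it is strongly connected. Let $B_z$ consist of $z$ and its out-neighbors in $R$, so that $|B_z| \le 2n/m$. Put $W_0=\{x\}$ and $W_{i+1}=\bigcup_{z \in W_i} B_z$. Then $W_n=V$.

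Try each vertex $x'$ of $T'$ as the image of $x$. Starting from the map $x \mapsto x'$, apply Lemma~\ref{lem:cover} to the families $(B_z)_{z \in W_i}$ for $i=0,\ldots,n-1$, using each output as the next coset of indices. The final coset consists of isomorphisms $T \to T'$, and includes all those sending $x$ to $x'$. Take the union over $x'$.

\emph{Case 4: all other tournaments.} By Theorem~\ref{thm:small}, exhaustive search finds a tuple $A$ of length $k$ as in (b). Let $W$ be the union of the classes over $A$ of size less than $n/m^k$, so that $|W|>m^{2k}$. Let $\mathcal H$ be the set of out-neighborhoods in $W$ of the vertices outside $W$. For $H \in \mathcal H$, let $B_H \subset V \setminus W$ be the corresponding set of vertices. Proposition~\ref{prop:profile} gives
\[
|B_H| \le 2n/m^{2k} \le n/m^k.
\]

Try each tuple $A'$ of the same type as the image of $A$. Apply Lemma~\ref{lem:cover} to the classes making up $W$, matched to the classes over $A'$ by their types. This gives a solvable coset from $W$ to its counterpart $W'$. It contains the restriction of each isomorphism sending $A$ to $A'$. By Lemma~\ref{lem:Miller}, we can cut it down to the elements that carry $\mathcal H$ onto $\mathcal H'$. It then defines a solvable coset from $W \sqcup \mathcal H$ to $W' \sqcup \mathcal H'$.

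Apply Lemma~\ref{lem:cover} again, to the singletons in $W$ together with the sets $B_H$. The result consists of isomorphisms $T \to T'$, and includes all those sending $A$ to $A'$. Take the union over $A'$.

\subsection{Proof of Theorem~\ref{thm:main}}

The recursion computes $\Iso(T,T')$, so it remains to bound its running time. Put $g(n)=40\log n/\log\log n$ for $n \ge n_0$, and $g(n)=g(n_0)$ for smaller $n$. This function is non-decreasing. We show by induction that the recursion tree has at most $n^g$ nodes, where $g=g(n)$.

In Case~1, the number of nodes is at most $1+n_1^g+n_2^g$, where $n_1+n_2=n$ and $n_1,n_2 \ge 1$. This is at most $n^g$. In Case~2, it is at most
\[
1+b^g+4b^2(n/b)^g \le 1+37 \cdot 3^{-g}\,n^g \le n^g.
\]
In Cases~3 and~4, there are at most $n^{5k}$ calls, each of order at most $n/(m/2)^k$; here $k=1$ in Case~3. Since $\log(m/2) \ge \frac15\log\log n$, we have $(m/2)^g \ge n^8$. The number of nodes is therefore at most
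\[
1+n^{5k} \cdot n^{g-8k} \le n^g.
\]

Apart from its recursive calls, each node takes time $n^{O(m)}$. The total time is $n^{g+O(m)}$, which is $n^{O(\log n/\log\log n)}$. \qed

\end{document}
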